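\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{{\rm E}\,}
\newcommand{\Var}{{\rm Var}\,}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Asymptotics for the Last Passage Time in the Planar Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study directed last passage percolation on the discrete Gaussian free field in a square of side $n$. The passage time is asymptotic to $n(\ln n)^{3/4}$ times a deterministic shape function. Up to a constant factor, this function is the solution of a singular boundary value problem. The slope of the geodesic, as a function of the logarithm of the scale, converges to a diffusion with no free parameters. For the branching random walk we show that the passage time also has the order $n(\ln n)^{3/4}$. This answers a question of Ganguly, Ginsburg and Nam.
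\end{abstract}

\section{Introduction}

Let $h$ be the discrete Gaussian free field in the square $\{0,\dots,n\}^2$. It vanishes on the boundary, and its density is proportional to $\exp(-\frac12\sum (h(v)-h(v'))^2)$, where the sum is over the edges. Our object is the last passage time
\[
L_n(z)=\max_{\pi}\sum_{v\in\pi}h(v),
\]
the maximum being taken over the up-right lattice paths from $0$ to $z$.

For independent weights with light enough tails the passage time grows linearly; see \cite{BSV} for the exact condition. The free field, however, is a superposition of about $\log_2 n$ fields, one for each dyadic scale, and each of them alone gives a passage time of order $n$. This yields the bound $O(n\ln n)$, but one does not expect a single path to be optimal on all scales at once.

The problem of finding the true order was raised by Ganguly, Ginsburg and Nam \cite{GGN}. They studied the hierarchical version of the field, the branching random walk. For $n=2^k$ it is defined on $\{0,\dots,n-1\}^2$ as the sum of independent standard Gaussian variables attached to the dyadic squares containing a given site. For its corner to corner passage time $L_n^{\rm BRW}$ they obtained a lower bound of order $n(\ln n)^{1/2}/\ln\ln n$, and showed that the fluctuations have order $n$. They left open the logarithmic correction, both for the branching random walk and for the free field. We determine it in both cases. For the free field we also find the exact asymptotics in every direction.

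Let $\psi$ be the positive solution of
\begin{equation}\label{ode}
\psi^3\psi''=-\frac1{(1+p^2)^{2}},\quad -1<p<1,\qquad \psi(\pm1)=0 .
\end{equation}
We shall see that it exists, is unique, and satisfies $\frac12(1-p^2)\le\psi^2\le1-p^2$.

\begin{theorem}\label{t1}
There is a constant $a\in(0,\infty)$, defined in Lemma \ref{la}, such that
\[
\frac{L_n(\lfloor nx\rfloor,\lfloor ny\rfloor)}{n(\ln n)^{3/4}}\ \longrightarrow\
\Big(\frac{4a}3\Big)^{3/4}(x+y)\,\psi\Big(\frac{y-x}{x+y}\Big)
\]
uniformly in $(x,y)\in[0,1]^2$, the limit being $0$ at the origin. The convergence holds for the expectations, and almost surely under any coupling of the fields for different $n$.
\end{theorem}

The slope of a displacement $(\Delta x,\Delta y)$ will mean $(\Delta y-\Delta x)/(\Delta x+\Delta y)$. Let $n=2^k$, let $\Gamma$ be a maximizing path for $L_n(n,n)$, and let $U$ be an independent uniform point of the time interval $[0,2n]$. Denote by $P_j$ the slope of $\Gamma$ over the dyadic time interval of length $2n2^{-j}$ that contains $U$.

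\begin{theorem}\label{t2}
Let $\tau_0<1$. As $k\to\infty$, the conditional law of $(P_{\lfloor\tau k\rfloor})_{0\le\tau\le\tau_0}$ given $h$ converges weakly, in probability, to the law of the diffusion
\[
dZ_\tau=\frac{(1+Z_\tau^2)\,\psi(Z_\tau)^2}{\sqrt{2(1-\tau)}}\,dW_\tau,\qquad Z_0=0 .
\]
\end{theorem}

\begin{theorem}\label{t3}
There are constants $0<c<C<\infty$ such that, for large $n=2^k$,
\[
c\,n(\ln n)^{3/4}\le \E L_n^{\rm BRW}\le C\,n(\ln n)^{3/4}.
\]
\end{theorem}

We do not evaluate $a$ in closed form, and we do not prove the existence of a limiting constant in Theorem \ref{t3}.

The guiding idea comes from the work of Carmona, Koralov and Molchanov \cite{CKM} on the parabolic Anderson problem. There the paths are given a budget, the number of jumps. The maximum of the Gaussian action is controlled by entropy and concentration estimates, its dependence on the budget follows from Brownian scaling, and the gain is then balanced against the price of the budget. In our problem the budget is the quadratic variation of the slope across scales. Its price is not known in advance, since it is the curvature of the shape function itself. The balance therefore becomes the differential equation (\ref{ode}).

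The constant $a$ comes from a variational problem in a Brownian potential. Otto, Palmieri and Wagner \cite{OPW} studied its semi-discrete version and proved the analogue of Lemma \ref{la}; see also \cite{DEP,OP}, and \cite{COP} for the related isoperimetric problem. We need a variant with a bound on the slope, and give separate proofs. The exponent $3/4$, and constructions by superposition of thin triangles, go back to Leighton and Shor \cite{LS}; see also \cite{T}. They reappear in the random field Ising model \cite{DW}, in Liouville first passage percolation \cite{DG}, and for heavy-tailed weights in \cite{GGN}. Our comparison of upper and lower limits with smooth test functions is in the spirit of \cite{BS}.

Section \ref{s2} contains the Gaussian estimates and a recursion in the scale. The two halves of Theorem \ref{t1} are proved in Sections \ref{s3} and \ref{s4}. Sections \ref{s5} and \ref{s6} are devoted to Theorems \ref{t2} and \ref{t3}.

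\section{Notations and Preliminary Considerations}\label{s2}

The letters $c,C$ stand for positive absolute constants. We use three classical facts \cite{AT,BLM}.

\begin{theorem}\label{G}
Let $G_i,\tilde G_i$ be separable centered Gaussian processes, and let $b_i$ be real numbers.

{\rm (a) (Borell)} If $\Var G_i\le\sigma^2$ and $\Psi=\sup(G_i+b_i)$ is finite, then $\E e^{x(\Psi-\E\Psi)}\le e^{x^2\sigma^2/2}$ for all real $x$. In particular, for $K$ such variables, dependent or not,
\[
\E\max_{j\le K}|\Psi_j-\E\Psi_j|\le\sigma\sqrt{2\ln 2K}.
\]

{\rm (b) (Sudakov--Fernique)} If $\Var(G_i-G_j)\le\Var(\tilde G_i-\tilde G_j)+\vartheta$ and the index set has $K$ elements, then
\[
\E\sup(G_i+b_i)\le\E\sup(\tilde G_i+b_i)+\sqrt{\vartheta\ln K}.
\]
For $\vartheta=0$ the index set may be infinite.

{\rm (c) (Dudley)} If ${\cal N}(x)$ is the covering number for the canonical metric $d$ of $G$, then
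$\E\sup_{d(i,j)\le\delta}|G_i-G_j|\le C\int_0^\delta\sqrt{\ln{\cal N}(x)}\,dx$.
\end{theorem}

The case $\vartheta>0$ of (b) follows from the case $\vartheta=0$ by adding to $\tilde G$ independent variables of variance $\vartheta/2$.

\medskip\noindent{\bf The model problem.}
Let $V_m$ be the space of continuous functions on $[0,1]$ that vanish at the endpoints and are linear on each dyadic interval of length $2^{-m}$. For a dyadic interval $I$ let $\varphi_I$ be the tent function supported by $I$, with slopes $1$ and $-1$. Every $u\in V_m$ has an expansion $u=\sum_{|I|>2^{-m}}\theta_I\varphi_I$, and
\[
\int u'^2=\sum|I|\theta_I^2,\qquad \|\varphi_I\|_1=|I|^2/4 .
\]
Let $B(u)$ be the integral of planar white noise over the signed region between the graph of $u$ and the axis. Then $\Var(B(u)-B(\tilde u))=\|u-\tilde u\|_1$. Put
\[
M_m=\E\sup_{u\in V_m}\Big(B(u)-\frac12\int u'^2\Big).
\]
For $x>0$ the process $B(xu)$ has the law of $\sqrt x\,B(u)$. Substituting $u\to(\sigma/\beta)^{2/3}u$, we obtain for $\sigma,\beta>0$
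\begin{equation}\label{scal}
\E\sup_{u\in V_m}\Big(\sigma B(u)-\frac\beta2\int u'^2\Big)=\sigma^{4/3}\beta^{-1/3}M_m .
\end{equation}

The next construction will be used twice.

\begin{lemma}\label{fam}
Let $m\ge1$, $K=\lceil m/2\rceil$ and $\theta=(8K)^{-1/2}$. There is a finite family of functions $u_\omega\in V_m$ with $|u_\omega'|\le1$ and, for each pair $\omega,\tilde\omega$, a collection ${\cal D}$ of disjoint dyadic intervals of length at least $2^{-m}$, such that:

{\rm (a)} $|u_\omega-u_{\tilde\omega}|\ge\theta|I|/6$ on the middle half of each $I\in{\cal D}$;

{\rm (b)} if $G$ is centered Gaussian and $\Var(G_\omega-G_{\tilde\omega})\ge\sum_{I\in\cal D}|I|^2$ for all pairs, then $\E\max G_\omega\ge cm$.
\end{lemma}

\begin{proof}
We use only the dyadic intervals of lengths $4^{-i}$, $0\le i<K$, and let $\omega$ assign a sign $\omega_I$ to each. Call $I$ active if the sum of $\theta\omega_J\varphi_J$ over its active strict ancestors $J$ has slope at most $1/2$ in modulus on $I$. Descendants of an inactive interval are inactive. Put $u_\omega=\theta\sum_{I\ \rm active}\omega_I\varphi_I$, so that $|u_\omega'|\le\frac12+\theta\le1$.

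Let ${\cal D}$ consist of the active intervals at which $\omega$ and $\tilde\omega$ differ, while agreeing at all strict ancestors. On the middle half of $I\in{\cal D}$ the term $\varphi_I$ contributes at least $\theta|I|/2$ to $|u_\omega-u_{\tilde\omega}|$. The descendants contribute at most $\theta|I|\sum_{i\ge1}4^{-i}=\theta|I|/3$. This proves (a).

Let $Y_\omega=\sum_{I\ \rm active}\omega_I|I|\xi_I$, with independent standard Gaussian $\xi_I$. The coefficients of $Y_\omega$ and $Y_{\tilde\omega}$ differ only at intervals contained in a member of ${\cal D}$. Hence $\Var(Y_\omega-Y_{\tilde\omega})\le\frac{16}3\sum_{\cal D}|I|^2$. Choose $\omega_I={\rm sign}\,\xi_I$. At a given point the successive slopes form a stopped simple random walk with step $\theta$. By Kolmogorov's inequality each $I$ is active with probability at least $1-4\theta^2K=1/2$, and this event is independent of $\xi_I$. Thus $\E\max Y_\omega\ge cK$, and (b) follows from Theorem \ref{G}(b).
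\end{proof}

\begin{lemma}\label{la}
The limit
$\displaystyle a=\lim_{m\to\infty}\frac{M_m}{m\ln2}=\inf_{m\ge1}\frac{M_m}{m\ln 2}$
exists, and $0<a<\infty$.
\end{lemma}

\begin{proof}
We have $M_1=\E\sup_\theta(W(\theta)-\theta^2)/2<\infty$, where $W$ is a two-sided Brownian motion. A function $u\in V_{m+l}$ is the sum of $u_0\in V_m$ and, on each dyadic $I$ of length $2^{-m}$, a copy of some $u_I\in V_l$ contracted by the factor $|I|$ in both coordinates. Moreover,
\[
\int u'^2=\int u_0'^2+\sum_I|I|\int u_I'^2,\qquad
\|u-\tilde u\|_1\le\|u_0-\tilde u_0\|_1+\sum_I|I|^2\|u_I-\tilde u_I\|_1 .
\]
Compare $B(u)$ with $B(u_0)+\sum|I|B_I(u_I)$, where the $B_I$ are independent copies of $B$. Theorem \ref{G}(b) gives $M_{m+l}\le M_m+M_l$. So the limit exists, is finite, and equals the infimum.

By Lemma \ref{fam}(a), $\|u_\omega-u_{\tilde\omega}\|_1\ge\frac\theta{12}\sum_{\cal D}|I|^2$. Therefore $\E\max B(u_\omega)\ge c\sqrt\theta\,m\ge cm^{3/4}$. By (\ref{scal}), $\beta^{-1/3}M_m\ge cm^{3/4}-\beta/2$. Taking $\beta=cm^{3/4}$ gives $a>0$.
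\end{proof}

We shall remove large slopes by a Calder\'on--Zygmund stopping rule. Given $u\in V_m$ and a level $\eta>0$, call a dyadic interval of length greater than $2^{-m}$ \emph{steep} if the mean of $u'$ over one of its halves exceeds $\eta$ in modulus. Let ${\cal E}$ be the union of the maximal steep intervals. Let $u^\flat$ be obtained from $u$ by linear interpolation on each of them. By maximality, $|(u^\flat)'|\le\eta$.

Suppose that $\rho$ is convex, $\rho(0)=0$, and $\rho(q)\ge\beta q^2/2$ for $|q|\le\eta$. Apply Jensen's inequality to the maximal steep intervals, and then to their halves. This gives
\begin{equation}\label{cz}
\int\rho(u')\ge\frac\beta2\int(u^\flat)'^2,\qquad \int\rho(u')\ge\frac{\beta\eta^2}4|{\cal E}| .
\end{equation}

\medskip\noindent{\bf The differential equation.}
Let $\psi_b$ solve the equation in (\ref{ode}) with $\psi_b(0)=b>0$ and $\psi_b'(0)=0$. It is even, concave, and increasing in $b$. The set of $b$ for which $\psi_b$ is positive on $[-1,1]$ is open. It contains all $b\ge2$. It contains no small $b$, since $\psi_b(1)\le b-1/(8b^3)$. So it is a half-line $(b_*,\infty)$ with $b_*>0$.

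For $b>b_*$ concavity gives $\psi_b(p)\ge b(1-|p|)$. Hence the decreasing limit $\psi=\psi_{b_*}$ is a positive solution on $(-1,1)$. It tends to zero at $\pm1$, for otherwise $b_*$ would belong to the half-line. By Dini's theorem, $\psi_b\to\psi$ uniformly as $b\downarrow b_*$.

At a positive maximum of the difference of two solutions, the second derivative of the difference would be positive. This proves uniqueness. The same argument compares $\psi$ with $\sqrt{1-p^2}$ and $\sqrt{(1-p^2)/2}$, for which the right side of (\ref{ode}) is replaced by $-1$ and $-1/4$. It gives the bounds stated in the Introduction.

Put $\kappa(p)=a(1+p^2)^{-2/3}$ and $g=(4a/3)^{3/4}\psi$. Then $g$, and also each function $(4a/3)^{3/4}\psi_b$, solves
\begin{equation}\label{bal}
\tfrac34\,w(p)=\kappa(p)\,|w''(p)|^{-1/3}.
\end{equation}

\medskip\noindent{\bf The field along paths.}
Until the end of the proof of (\ref{upper}), $h$ denotes the free field on all of $\mathbb Z^2$, pinned at the origin. Its increments are stationary. If $\sum\nu(v)=0$, then \cite[Chapter 4]{LL}
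\begin{equation}\label{pot}
\Var\sum\nu(v)h(v)=-\sum\nu(v)\nu(v'){\cal K}(v-v'),
\end{equation}
where ${\cal K}(0)=0$ and ${\cal K}(v)=\frac1{2\pi}\ln|v|+{\rm const}+O(|v|^{-2})$.

We pass to the coordinates $t=x+y$, $s=y-x$. An up-right path becomes a function $s=\pi(t)$ with slopes $\pm1$. Let $X(\pi)$ be the sum of $h$ over its vertices other than the first. If $\pi,\tilde\pi$ have the same endpoints, then
\begin{equation}\label{area}
\Var(X(\pi)-X(\tilde\pi))\le\int|\pi-\tilde\pi|\,dt .
\end{equation}
Indeed, the difference is a signed sum, over the unit cells between the paths, of the terms
\[
[h(x,y+1)-h(x,y)]-[h(x+1,y)-h(x,y)].
\]
Different cells use different edges, and each cell has area $2$ in the new coordinates. A linear combination of the edge increments of a free field has variance at most the sum of the squared coefficients, and (\ref{area}) follows. This argument applies to zero boundary conditions as well.

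A \emph{chord} $\gamma$ is a segment joining two lattice points that can be connected by an up-right path. It has a duration $T$ and a slope $p\in[-1,1]$. Place its initial point at the origin. Call a function $u$ on $[0,1]$ \emph{admissible} if it is Lipschitz, $u(0)=u(1)=0$, and $|p+u'|\le1$. For such $u$ and integer $t$ put
\[
F_u(t)=pt+Tu(t/T),\qquad \pi_u(t)=2\lfloor(F_u(t)+t)/2\rfloor-t .
\]
Then $\pi_u$ is a lattice path with the endpoints of $\gamma$, at a bounded distance from $F_u$. Every such lattice path arises in this way. Define
\[
H_\gamma(u)=\frac{X(\pi_u)-X(\pi_0)}T,\qquad \Phi(\gamma)=\max_uH_\gamma(u),\qquad A(T,p)=\E\Phi(\gamma)\ge0 .
\]
By (\ref{area}), $\Var H_\gamma(u)\le1$. The quantity $TA(T,p)=\E\max X(\pi)$ does not decrease when a step is appended to the chord, since the added weight has mean zero. We shall prove that
\begin{equation}\label{main}
\frac{A(T,p)}{(\ln T)^{3/4}}-g(p)\to0\quad\hbox{as }T\to\infty,\hbox{ uniformly in }p .
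\end{equation}

\begin{lemma}\label{var}
Let $T\ge2$ and let $u,\tilde u$ be admissible. Put $D=\Var(H_\gamma(u)-H_\gamma(\tilde u))$. Then $D\le\|u-\tilde u\|_1+C/T$. If $|u'|,|\tilde u'|\le\eta\le1$, then
\[
\Big|D-\frac{\|u-\tilde u\|_1}{1+p^2}\Big|\le C\sqrt\eta\,\|u-\tilde u\|_1+\frac{C\ln T}T .
\]
\end{lemma}

\begin{proof}
The first bound follows from (\ref{area}). For the second, write $F=F_u$ and $\tilde F=F_{\tilde u}$. Let $\chi(t,s)=1_{s>F(t)}-1_{s>\tilde F(t)}$ for $0\le t\le T$, and $\chi=0$ for other $t$. Put $V=\|\chi\|_2^2=T^2\|u-\tilde u\|_1$. The distribution $\nu=\partial_s\chi$ is the difference of the images of $dt$ on the two graphs. Let
\[
\|\nu\|_*^2=\frac1{(2\pi)^2}\int\frac{|\hat\nu(k)|^2}{|k|^2}\,dk=-\frac1{2\pi}\iint\ln|z-z'|\,d\nu(z)\,d\nu(z').
\]
Use (\ref{pot}), and replace the double sums over time by double integrals over the graphs. The additive constants cancel. A pair of times at distance $l\ge20$ produces an error $O(1/l)$. A closer pair produces an error $O(\ln T)$, since the logarithm is locally integrable. Hence
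\[
T^2D=\|\partial_s\chi\|_*^2+O(T\ln T).
\]

Let $e=(1,p)/\sqrt{1+p^2}$ and $e'=(-p,1)/\sqrt{1+p^2}$. By Plancherel's theorem,
\[
\|\partial_e\chi\|_*^2+\|\partial_{e'}\chi\|_*^2=V .
\]
Also $\partial_s=(p\,\partial_e+\partial_{e'})/\sqrt{1+p^2}$. So it is enough to show that $\|\partial_e\chi\|_*\le C\sqrt{\eta V}$.

Put $d=\tilde F-F$ and, for $0\le t\le T$,
\[
\zeta(t,s)=(s-F)_+-(s-\tilde F)_+-{\rm sign}(d)\min\{\eta(s-F)_+,|d|\}.
\]
Extended by zero, $\zeta$ is Lipschitz. It vanishes unless $F-|d|\le s\le F+|d|/\eta$, and this set has area at most $2V/\eta$. Since $|F'-p|,|\tilde F'-p|\le\eta$, we have $|\partial_e\zeta|\le4\eta$. Thus $\|\partial_e\zeta\|_2^2\le32\eta V$. Next, $\chi-\partial_s\zeta$ has modulus $\eta$ on a set of area $V/\eta$ and is zero elsewhere. Finally,
\[
\partial_e\chi=\partial_s(\partial_e\zeta)+\partial_e(\chi-\partial_s\zeta),
\]
and a derivative in a unit direction is a contraction from $\|\cdot\|_2$ to $\|\cdot\|_*$. Therefore $\|\partial_e\chi\|_*\le7\sqrt{\eta V}$.
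\end{proof}

Suppose that $T=2^mr$, with integers $m,r\ge1$. Let $S_m(\gamma)$ be the set of admissible $u\in V_m$ for which the graph of $F_u$ passes through lattice points at all times divisible by $r$. It has at most $(r+1)^{2^m}$ elements, and $\int u'^2\le1$ for each of them. Apply Theorem \ref{G}(b), the first bound of Lemma \ref{var}, and (\ref{scal}) with $\beta=m^{3/4}$. Since $M_m\le mM_1$, we get
\begin{equation}\label{crude}
\E\max_{u\in S_m(\gamma)}H_\gamma(u)\le\beta^{-1/3}M_m+\frac\beta2+C\sqrt{\frac{\ln(r+1)}r}\le Cm^{3/4}.
\end{equation}
Taking $r=1$ and using the monotonicity of $TA$, we see that $A(T,p)\le C(\ln T)^{3/4}$ for all $T\ge2$.

Now maximize first over the paths through prescribed points at the times divisible by $r$. This gives
\begin{equation}\label{dp}
\Phi(\gamma)=\max_{u\in S_m(\gamma)}\Big(H_\gamma(u)+2^{-m}\sum_i\Phi(\gamma_i)\Big),
\end{equation}
where the $\gamma_i$ are the sides of the polygon $F_u$. At most $(T+1)^4$ chords can occur as sides. By Theorem \ref{G}(a) all the $\Phi(\gamma_i)$ can be replaced by their means simultaneously:
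\begin{equation}\label{rec}
A(T,p)=\E\max_{u\in S_m(\gamma)}\Big(H_\gamma(u)+\int_0^1A(r,p+u')\,dt\Big)+O(\sqrt{\ln T}).
\end{equation}

Let $N$ be large and $0<\ep<1$. We call $(\gamma,m)$ an \emph{$(N,\ep)$-block} if
\[
T=2^mr,\qquad r\ge N^2,\qquad \ln T\le2N,\qquad |m\ln2-\ep N|\le1 .
\]
For a block and a function $\rho$ on $[-1-p,1-p]$ we put
\[
J(\rho)=\E\max_{u\in S_m(\gamma)}\Big(N^{-3/4}H_\gamma(u)-\int\rho(u')\Big).
\]
For concave $w$, differentiable at $p$, we write $w_p(q)=w(p)+w'(p)q-w(p+q)$. Since $\int u'=0$, we have $\int w(p+u')=w(p)-\int w_p(u')$.

Before turning to the proofs, we explain informally where (\ref{bal}) comes from. Suppose that $A\approx N^{3/4}g(p)$ with $N=\ln T$, and take $r=T^{1-\ep}$. Then (\ref{rec}) becomes
\[
g(p)\approx(1-\ep)^{3/4}g(p)+J(g_p).
\]
For small $\ep$ the relevant slopes $u'$ are small. So $g_p(q)$ can be replaced by $|g''(p)|q^2/2$, and $H_\gamma$ by $(1+p^2)^{-1/2}B$. By (\ref{scal}), $J(g_p)\approx\ep\kappa(p)|g''(p)|^{-1/3}$. The terms of order $\ep$ give (\ref{bal}).

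\section{Proof of the Lower Bound}\label{s3}

We first show that a bound on the slope costs little in the model problem.

\begin{lemma}\label{trunc}
For every $\eta>0$ there is $R$ such that, for all $m$,
\[
M_m^R:=\E\sup_{u\in V_m,\ |u'|\le R\sqrt m}\Big(B(u)-\frac12\int u'^2\Big)\ge(a-\eta)\,m\ln2 .
\]
\end{lemma}

\begin{proof}
Apply the stopping rule at the level $R\sqrt m$. Then $u=u^\flat+\sum_{I\subset{\cal E}}\theta_I\varphi_I$, and the energy $\int u'^2$ splits accordingly. By the triangle inequality in $L^1$, the increments of $B(u)$ have no larger variance than those of
\[
B(u^\flat)+\sum_{I\subset{\cal E}}\tfrac12|I|\,W_I(\theta_I),
\]
where the $W_I$ are independent two-sided Brownian motions, independent of $B$.

The variables $Z_I=\sup_\theta(W_I(\theta)-\theta^2)/2$ have a common integrable law. By (\ref{cz}), $m|{\cal E}|\le2R^{-2}\int u'^2$. So for every $L>0$
\[
\sum_{I\subset{\cal E}}|I|Z_I\le\frac{2L}{R^2}\int u'^2+\sum_{I}|I|(Z_I-L)_+ ,
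\]
all sums being over $|I|>2^{-m}$. Theorem \ref{G}(b) and (\ref{scal}), with $\beta=1+4L/R^2$, now give
\[
(1+4L/R^2)^{-1/3}M_m\le M_m^R+m\,\E(Z_I-L)_+ .
\]
Since $M_m\ge am\ln2$, it remains to choose $L$ large and then $R$ large.
\end{proof}

\begin{proposition}\label{low}
Let $\beta>0$, let $\eta>0$ be small enough, and let $\ep\le\ep_0(\beta,\eta)$. Suppose that $|p|\le1-\eta$ and that $\rho(q)\le\beta q^2/2$ for $|q|\le\eta$. Then for $(N,\ep)$-blocks, as $N\to\infty$,
\[
J(\rho)\ge\ep\beta^{-1/3}\big(\kappa(p)-C\sqrt\eta\big)-o(1).
\]
\end{proposition}

\begin{proof}
Put $\sigma^2=(1+p^2)^{-1}-C\sqrt\eta$, with $C$ from Lemma \ref{var}, and take $R$ from Lemma \ref{trunc}. The substitution used in (\ref{scal}), with amplitude $\sigma N^{-3/4}$, turns the bound $R\sqrt m$ on the slope into $(\sigma/\beta)^{2/3}R\sqrt{m/N}$. For small $\ep$ and large $N$ this is at most $\eta/2$. Therefore
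\begin{equation}\label{l1}
\E\sup_{u\in V_m,\ |u'|\le\eta/2}\Big(\frac{\sigma B(u)}{N^{3/4}}-\frac\beta2\int u'^2\Big)\ge\sigma^{4/3}\beta^{-1/3}(a-\eta)\ep-o(1).
\end{equation}

Round the vertices of $F_u$ down to the lattice. We obtain $\hat u\in S_m(\gamma)$ with
\[
\|u-\hat u\|_\infty\le2/T,\qquad |u'-\hat u'|\le2/r,\qquad |\hat u'|\le\eta .
\]
The energy changes by $O(1/r)$. The unit ball of $V_m$ in the uniform norm has covering numbers at most $(3/x^2)^{2^m}$, $x\le1$, in the canonical metric of $B$. By Theorem \ref{G}(c),
\[
\E\sup|B(u)-B(\hat u)|\le C\sqrt{(\ln T)/r}=o(1).
\]
So (\ref{l1}) remains true with the supremum taken over those $u\in S_m(\gamma)$ for which $|u'|\le\eta$.

On this finite set we replace $\sigma B$ by $H_\gamma$, using Lemma \ref{var} and Theorem \ref{G}(b). The error is at most $CN^{-3/4}(\ln T)/\sqrt r=o(1)$.
\end{proof}

Fix $0<\delta<g(0)$. Put $w=g-\delta$ and
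\[
\lambda=\liminf_{T\to\infty}\ \min_{p:\,w(p)>0}\ \frac{A(T,p)}{w(p)(\ln T)^{3/4}} .
\]
Suppose that $\lambda<1$. Take a sequence of chords along which the lower limit is attained and the slopes converge to some $p_*$. Then $w(p_*)\ge0$, so $|p_*|<1$. Since $A\ge0$, we have, uniformly in all slopes $q$,
\[
A(r,q)\ge(\ln r)^{3/4}(\lambda w(q)-o(1))\quad\hbox{as }r\to\infty .
\]

Let $N=\ln T$ and $m=\lfloor\ep N/\ln2\rfloor$. Shorten each chord by fewer than $2^m$ steps, so that its duration is divisible by $2^m$. This produces $(N,\ep)$-blocks with $\ln r=(1-\ep+o(1))N$, whose slopes $p$ still tend to $p_*$. By the monotonicity of $TA$ and by (\ref{rec}),
\[
\lambda w(p_*)\ge\lambda(1-\ep)^{3/4}w(p_*)+\limsup J\big(\lambda(1-\ep)^{3/4}w_p\big).
\]
Take $\beta=|g''(p_*)|$. Because $\lambda<1$, Proposition \ref{low} applies for all small $\eta$. Divide by $\ep$, let $\ep\to0$, and then let $\eta\to0$. By (\ref{bal}),
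\[
\tfrac34\lambda w(p_*)\ge\kappa(p_*)|g''(p_*)|^{-1/3}=\tfrac34g(p_*).
\]
This is impossible, so $\lambda\ge1$. As $\delta$ is arbitrary,
\begin{equation}\label{lower}
\liminf_{T\to\infty}\ \min_p\big(A(T,p)(\ln T)^{-3/4}-g(p)\big)\ge0 .
\end{equation}

\section{Proof of the Upper Bound}\label{s4}

Now all paths have to be considered, including those to which the second estimate of Lemma \ref{var} does not apply. We show that the steep parts of a path cost more than they can gain.

\begin{proposition}\label{up}
Let $\beta>0$, $0<\eta\le1/2$ and $\ep^{3/4}\le c\beta\eta^3$. Suppose that $\rho$ is convex on $[-1-p,1-p]$, that $\rho(0)=0$, and that $\rho(q)\ge\beta q^2/2$ for $|q|\le\eta$. Then for $(N,\ep)$-blocks, as $N\to\infty$,
\[
J(\rho)\le\ep\beta^{-1/3}\big(\kappa(p)+C\sqrt\eta\big)+o(1).
\]
The error is uniform in the block, in $\rho$, and in $\beta$ bounded away from zero.
\end{proposition}

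\begin{proof}
Apply the stopping rule at the level $\eta$ to $u\in S_m(\gamma)$. A maximal steep interval $I$, of length $2^{-j}$, determines a chord $\gamma_I$ of $F_u$ and a function $u_I\in S_{m-j}(\gamma_I)$. We have
\[
H_\gamma(u)-H_\gamma(u^\flat)=\sum_I|I|\,H_{\gamma_I}(u_I).
\]
Let $\Delta$ be the largest deviation of $\max_{S_{m-j}(\gamma_I)}H_{\gamma_I}$ from its mean, over all chords that can occur as $\gamma_I$. By Theorem \ref{G}(a), $\E\Delta\le C\sqrt N$. By (\ref{crude}), simultaneously for all $u$,
\[
N^{-3/4}\big(H_\gamma(u)-H_\gamma(u^\flat)\big)\le C\ep^{3/4}|{\cal E}|+N^{-3/4}\Delta .
\]
On the other hand, a convex combination of the inequalities (\ref{cz}) gives
\[
\int\rho(u')\ge\frac{(1-\eta)\beta}2\int(u^\flat)'^2+\frac{\beta\eta^3}4|{\cal E}| .
\]
By the assumption on $\ep$, the last term absorbs $C\ep^{3/4}|{\cal E}|$. Hence
\[
J(\rho)\le\E\max_{u}\Big(N^{-3/4}H_\gamma(u^\flat)-\frac{(1-\eta)\beta}2\int(u^\flat)'^2\Big)+CN^{-1/4}.
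\]

The functions $u^\flat$ are admissible, belong to $V_m$, and have slopes at most $\eta$ in modulus. There are at most $(r+1)^{2^m}$ of them. By Lemma \ref{var}, Theorem \ref{G}(b) and (\ref{scal}), the last expectation is at most
\[
\Big(\frac1{1+p^2}+C\sqrt\eta\Big)^{2/3}\big((1-\eta)\beta\big)^{-1/3}\frac{M_m}N+\frac{C\ln T}{N^{3/4}\sqrt r}.
\]
It remains to note that $M_m/N\to a\ep$.
\end{proof}

Fix $b>b_*$ and put $w=(4a/3)^{3/4}\psi_b$. This function is smooth and positive on $[-1,1]$, and $w''<0$. Let
\[
\lambda=\limsup_{T\to\infty}\ \max_p\ \frac{A(T,p)}{w(p)(\ln T)^{3/4}} .
\]
It is finite by the bound following (\ref{crude}). Suppose that $\lambda>1$. Take chords along which the upper limit is attained and the slopes converge to some $p_*\in[-1,1]$. Choose $N$ and $m$ as in Section \ref{s3}, and this time lengthen the chords to obtain blocks. By (\ref{rec}),
\[
\lambda w(p_*)\le\lambda(1-\ep)^{3/4}w(p_*)+\liminf J\big(\lambda(1-\ep)^{3/4}w_p\big).
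\]
Because $\lambda>1$, Proposition \ref{up} applies with $\beta=|w''(p_*)|$ when $\eta$, and then $\ep$, are small. Dividing by $\ep$, and letting $\ep\to0$ and then $\eta\to0$, we get
\[
\tfrac34\lambda w(p_*)\le\kappa(p_*)|w''(p_*)|^{-1/3}=\tfrac34w(p_*).
\]
This is a contradiction, so $\lambda\le1$. Letting $b\downarrow b_*$, we conclude that
\begin{equation}\label{upper}
\limsup_{T\to\infty}\ \max_p\big(A(T,p)(\ln T)^{-3/4}-g(p)\big)\le0 .
\end{equation}
Together with (\ref{lower}) this proves (\ref{main}).

It remains to return to the square. For a finite set $D$ not containing the origin, let $h^D$ be the free field that vanishes outside $D$. By the Markov property, enlarging $D$, or passing to the whole plane, adds an independent centered field. By Jensen's inequality this can only increase $\E\Phi(\gamma)$ and $J(\rho)$. Thus (\ref{upper}) and Proposition \ref{up} hold for the field in the square and all chords in the square.

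For the lower bound it is enough to consider $h^D$, where $D$ is the interior of the lattice rectangle with diagonal $\gamma$. Fix a small $\delta>0$. If $|p|>1-\delta$, then $g(p)\le C\sqrt\delta$, and we use $\E\Phi\ge0$. Otherwise let $D'$ be the concentric rectangle obtained by removing a fraction $\delta$ from each end of each side, with rounding to the lattice.

Write $h=h^D+f$, with $f$ independent of $h^D$. The covariance of $h^D$ is
\begin{equation}\label{green}
{\rm E}_v\,{\cal K}(S-v')-{\cal K}(v-v'),
\end{equation}
where $S$ is the exit point from $D$ of the simple random walk started at $v$ \cite[Chapter 4]{LL}. For $v'\in D'$ we have ${\cal K}(S-v')=\frac1{2\pi}\ln T+O_\delta(1)$. It follows that $\Var(f(v)-f(v'))=O_\delta(1)$ for $v,v'\in D'$. The expected oscillation of $f$ on $D'$ is therefore $O_\delta(\sqrt{\ln T})$.

Use fixed paths up to the first corner of $D'$ and after the last one, and optimize inside $D'$. By (\ref{main}), for the field $h^D$,
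\[
\E\Phi(\gamma)\ge\big((1-2\delta)g(p)-o(1)\big)(\ln T)^{3/4}.
\]
We have proved that, for the field in the square,
\begin{equation}\label{sq}
\E\Phi(\gamma)=(g(p)+o(1))(\ln T)^{3/4}\quad\hbox{as }T\to\infty,
\end{equation}
uniformly in $n$ and in all chords in the square.

This gives Theorem \ref{t1} for the expectations. By (\ref{green}) the covariance in the square is at most $C+\frac1{2\pi}\ln\frac n{1+|v-v'|}$, so $\Var X(\pi)\le Cn^2$ for every path. Theorem \ref{G}(a) gives
\[
{\rm Prob}\Big\{\max_z|L_n(z)-\E L_n(z)|>\delta n(\ln n)^{3/4}\Big\}\le2(n+1)^2e^{-c\delta^2(\ln n)^{3/2}}.
\]
The right side is summable in $n$, and Theorem \ref{t1} follows from the Borel--Cantelli lemma.

\section{Proof of the Diffusion Limit}\label{s5}

From now on $h$ is again the field in the square. Put $N=\ln n$ and $G(\tau,p)=(1-\tau)^{3/4}g(p)$. Given $h$, the sequence $P_j$ is a martingale. We compute its quadratic variation by perturbing the price in Proposition \ref{up}.

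Fix $\tau_0<1$, $p_0<1$ and a small $\ep$. For a multiple $\tau\le\tau_0$ of $\ep$, put $j=\lfloor\tau k\rfloor$ and $m=\lfloor(\tau+\ep)k\rfloor-j$. Let $\gamma$ be the chord of $\Gamma$ over a dyadic time interval of length $2n2^{-j}$, and suppose that its slope satisfies $|p|\le p_0$. Let $u\in S_m(\gamma)$ be the polygon inscribed in this piece of $\Gamma$. Given $h$ and the time interval, $P_{j+m}-P_j$ has the law of $u'$ at a uniform point.

Below, $o(\ep)$ denotes an error with the following property. For each $\delta>0$ and each sufficiently small $\ep$, with probability tending to one as $n\to\infty$, it is at most $\delta\ep$ in modulus simultaneously for all $\tau$ and $\gamma$ as above.

Pieces of $\Gamma$ are maximizing paths, so $u$ attains the maximum in (\ref{dp}). Apply (\ref{sq}) and Theorem \ref{G}(a) to all the $O(n^4)$ chords in the square. We obtain
\[
N^{-3/4}H_\gamma(u)=G(\tau,p)-\int G(\tau+\ep,p+u')+o(\ep).
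\]
Let $\beta=|\partial_p^2G(\tau,p)|$, which is bounded above and below. Let $\rho_0=w_p$ for $w=G(\tau+\ep,\cdot)$. By (\ref{bal}), $-\partial_\tau G=\kappa(p)\beta^{-1/3}$. Therefore
\begin{equation}\label{g1}
N^{-3/4}H_\gamma(u)-\int\rho_0(u')=\ep\kappa(p)\beta^{-1/3}+o(\ep).
\end{equation}

Let $\phi(q)$ be $q^2$ or $q^4$. Since $|\psi''|\ge1/4$, the function $\rho_0+\mu\phi$ is convex when $|\mu|$ is small enough, depending only on $\tau_0$. Apply Proposition \ref{up} to it, with $\eta$ small, and then Theorem \ref{G}(a) to all chords. For each fixed small $\mu$ this gives
\[
N^{-3/4}H_\gamma(u)-\int(\rho_0+\mu\phi)(u')\le\ep\kappa(p)\big(\beta+\mu\phi''(0)\big)^{-1/3}+o(\ep).
\]
Subtracting (\ref{g1}), we find
\[
\mu\int\phi(u')\ge\tfrac13\mu\,\ep\,\kappa(p)\beta^{-4/3}\phi''(0)-O(\mu^2\ep)-o(\ep).
\]
Here $\mu$ can be arbitrarily small and of either sign. Hence
\begin{equation}\label{g2}
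\int u'^2=\ep\,v(\tau,p)+o(\ep),\qquad \int u'^4=o(\ep),
\end{equation}
where, by (\ref{bal}) and (\ref{ode}),
\[
v(\tau,p)=\tfrac23\kappa(p)\beta^{-4/3}=\frac{g(p)}{2(1-\tau)|g''(p)|}=\frac{(1+p^2)^2\psi(p)^4}{2(1-\tau)} .
\]

Let $\ep=\ep_n\to0$ so slowly that (\ref{g2}) holds with probability tending to one, with errors uniformly small relative to $\ep_n$. Condition on a field for which it holds. Observe the martingale at the multiples of $\ep$, up to the first such time at which $|P|>p_0$. The sum of the fourth moments of its increments tends to zero. By Doob's inequality, so does the largest oscillation between consecutive observations, in probability. The predictable quadratic variation is $\int v(\tau,P)\,d\tau+o(1)$.

We use the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}. It states that martingales converge to the solution of $dZ=\sqrt v\,dW$ if the largest jumps of the martingales in $L^2$, and of their predictable variations in $L^1$, tend to zero, the predictable variations differ from $\int v$ by $o(1)$, and $v$ is continuous with a well posed martingale problem. To apply it, freeze $v$ at its boundary values for $|p|>p_0$, and continue our process after the stopping time as a diffusion with this coefficient. The frozen coefficient is positive and Lipschitz, so the theorem gives convergence up to the exit from $[-p_0,p_0]$.

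Finally, $\psi^2\le1-p^2$ implies that ${\rm artanh}\,Z$ has bounded drift and diffusion coefficients on $[0,\tau_0]$. So the probability of this exit tends to zero as $p_0\to1$. Theorem \ref{t2} is proved.

\section{Proof of the Bounds for the Branching Random Walk}\label{s6}

Let $n=2^k$. The branching random walk is discontinuous across dyadic lines, and (\ref{area}) fails for it. We therefore argue directly.

\medskip\noindent{\bf The lower bound.}
Take the chord from $(0,0)$ to $(n/2,n/2)$, and the functions $u_\omega$ of Lemma \ref{fam} with $m=\lfloor k/2\rfloor$. Continue the paths $\pi_{u_\omega}$ to the far corner in a fixed way. The variance of the difference of the weights of two such paths is $\sum_Q(n_Q-\tilde n_Q)^2$, where $n_Q$ and $\tilde n_Q$ count their visits to the dyadic square $Q$.

Let $I\in{\cal D}$. During the middle half of the time interval $nI$ the two paths differ by at least $\theta n|I|/6-2$. Choose a power of two $r$ with $\theta n|I|/100<r\le\theta n|I|/50$. For large $n$ it is at least $1$.

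In a square of side $r$ each of the coordinates $t,s$ varies by less than $2r$. So the squares of side $r$ that the first path visits during this middle half are not visited by the second path at all. There are at most $n|I|/r$ of these squares, and they receive at least $n|I|/3$ visits. By the Cauchy--Schwarz inequality they contribute at least $cn|I|r\ge c\theta n^2|I|^2$ to the variance.

The time ranges of these squares lie in $nI$, so different $I\in{\cal D}$ use different squares. Lemma \ref{fam}(b) now gives
\[
\E L_n^{\rm BRW}\ge cn\sqrt\theta\,m\ge cn(\ln n)^{3/4}.
\]

\medskip\noindent{\bf The upper bound.}
By symmetry it suffices to bound the expected maximum of the sum over those vertices from which the path makes a horizontal step. Describe the path by the nondecreasing function $f$ on $[0,n]$ whose value at an integer $y<n$ is the abscissa at which the path enters the row $y$. We put $f(n)=n-1$ and interpolate linearly.

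For a dyadic interval $I=[I^-,I^+]\subset[0,n]$ with $|I|\ge1$, let $Y_I(x)$ be the variable attached to the dyadic square that has vertical projection $I$ and lies over $x$. The functions $Y_I$ are independent. For dyadic $J$ put
\[
X_J(f)=\sum_{I\subset J}\int_{f(I^-)}^{f(I^+)}Y_I(x)\,dx .
\]
The sum we want to bound is $X_{[0,n]}(f)$. If $|\phi|\le1$ and $\|\phi\|_1\le D$, then
\begin{equation}\label{b1}
\Var\int\phi\,Y_I\,dx\le D\min(D,|I|).
\end{equation}

For integers $0\le x\le x'<n$ let $\Psi(J,x,x')$ be the maximum of $X_J(f)$ over the paths with $f(J^-)=x$ and $f(J^+)=x'$. Put
\[
\Omega(J,x,x')=|J|^{1/3}(|J|+x'-x)^{2/3}.
\]
Let $K$ be the smallest number such that $\E\Psi\le Kk^{3/4}\Omega$ for all triples. There are finitely many triples, so $K<\infty$. We must show that $K\le C$.

By (\ref{b1}), $\Var X_J(f)\le2(x'-x)|J|\le2\Omega^2$. Let $\Delta$ be the maximum, over all triples, of $(|\Psi-\E\Psi|+|X_J(\ell)|)/\Omega$, where $\ell$ is the linear function with the given endpoint values. By Theorem \ref{G}(a), $\E\Delta\le C\sqrt k$.

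Fix a triple with $|J|\ge2$; for $|J|=1$ we have $\E\Psi=0$. Put $\Lambda=128(1+(x'-x)/|J|)$. Call a dyadic $I\subset J$ with $|I|\ge2$ steep if the mean of $f'$ over one of its halves exceeds $\Lambda$. The maximal steep intervals have total length at most $2(x'-x)/\Lambda\le|J|/64$. By H\"older's inequality, the values of $\Omega$ for these intervals add up to at most $\Omega(J,x,x')/4$. Let $f^\flat$ be obtained by linear interpolation on them. Then $0\le(f^\flat)'\le\Lambda$, and
\begin{equation}\label{b2}
X_J(f)\le X_J(f^\flat)+\tfrac14(Kk^{3/4}+\Delta)\,\Omega .
\end{equation}

Write $f^\flat=\ell+\sum\theta_I\varphi_I$, so that $\sum|I|\theta_I^2\le\Lambda^2|J|$. For two such functions put
\[
d(y)=\tfrac12\sum_{I\ni y}|I|\,|\theta_I-\tilde\theta_I| .
\]
If $y$ is a non-integer point of a dyadic interval of length $r$, the two functions differ by at most $d(y)$ at the endpoints of that interval. The corresponding ranges of integration then have a symmetric difference of length at most $D_r(y)=2\min(d(y),\Lambda r)$. By (\ref{b1}), with $r$ running over the powers of two,
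\begin{align*}
\Var\big(X_J(f^\flat)-X_J(\tilde f^\flat)\big)&\le\int_J\sum_r\frac{D_r\min(D_r,r)}r\,dy\\
&\le C\ln\Lambda\int_Jd(y)\,dy\le C\ln\Lambda\sum_I|I|^2|\theta_I-\tilde\theta_I| .
\end{align*}
For the second inequality, note that the ranges $r\le d/\Lambda$ and $r>d$ give geometric series. Between them there are $O(\ln\Lambda)$ terms, each at most $2d$.

By Theorem \ref{G}(b) we may replace $X_J(f^\flat)$ by $C\sqrt{\ln\Lambda}\sum|I|W_I(\theta_I)$, with independent two-sided Brownian motions $W_I$. Since $\E\sup_\theta(W(\theta)-\beta\theta^2)=C\beta^{-1/3}$, we get for every $\beta>0$
\[
\E\max_fX_J(f^\flat)\le C\sqrt{\ln\Lambda}\,|J|\,\big(k\beta^{-1/3}+\beta\Lambda^2\big).
\]
For $\beta=k^{3/4}\Lambda^{-3/2}$ the right side is at most
\[
Ck^{3/4}|J|\sqrt{\Lambda\ln\Lambda}\le Ck^{3/4}\Omega .
\]
Together with (\ref{b2}) this yields $K\le C+K/4$, and so $K\le C$. For $J=[0,n]$ we have $\Omega\le2n$, which finishes the proof of Theorem \ref{t3}.

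\end{document}
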